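\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}\nc{\Gr}{\on{Gr}}\nc{\Sym}{\on{Sym}}\nc{\DM}{\on{DM}}
\nc{\CH}{\on{CH}}\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}\nc{\Maps}{\on{Maps}}
\nc{\uHom}{\underline{\Hom}}\nc{\Res}{\on{Res}}\nc{\Spec}{\on{Spec}}
\nc{\one}{\mathbf 1}\nc{\BQ}{\mathbb Q}\nc{\BZ}{\mathbb Z}\nc{\BA}{\mathbb A}
\nc{\BP}{\mathbb P}\nc{\BG}{\mathbb G}\nc{\BF}{\mathbb F}\nc{\BD}{\mathbb D}
\nc{\BL}{\mathbb L}\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\CE}{\mathcal E}
\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}\nc{\CY}{\mathcal Y}\nc{\CZ}{\mathcal Z}
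\nc{\ft}{\mathfrak t}\nc{\sT}{\mathsf T}\nc{\sC}{\mathsf C}\nc{\bE}{\overline E}

\begin{document}

\title[The motivic Atiyah-Bott formula]{The motivic Atiyah-Bott formula \\ for the moduli space of bundles on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

\sssec{}
Let $X$ be a smooth complete connected curve over an algebraically closed field $k$, with function field $K$. By a \emph{group-scheme} we mean a smooth affine group-scheme $G$ over $X$ with connected fibers.

The product formula of Gaitsgory and Lurie, and the Atiyah-Bott formula that results from it (\cite[Sects. 14 and 19]{Ga}), compute the $\ell$-adic cohomology of $\Bun_G$ when the generic fiber $G_K$ is semi-simple and simply connected. Working with rational coefficients, we strengthen both in two directions. We compute the \emph{Voevodsky motive} of $\Bun_G$. We also remove the hypothesis on $G_K$: entirely in characteristic $0$, and up to the following condition in characteristic $p$.

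Call $G_K$ \emph{admissible} if it has a split unipotent normal subgroup such that the quotient is commutative or pseudo-reductive. Reductive groups are admissible. In characteristic $0$, all groups are.

\sssec{} \label{sss:statement}
Write $M(\CY)$ for the motive of a stack, $h(\CY)$ for its dual, and $\{n\}=(n)[2n]$. The algebras $h(BG_x)$ are the !-fibers of a commutative algebra $\CB_G$ in motivic sheaves on $X$. Let $\int_X$ be the left adjoint of !-pullback from the point to $X$, taken on commutative algebras. This is the ``Euler product" over $X$ of \cite{GL}. The universal bundle gives a map
$$A_G:=\int_X\CB_G\to h(\Bun_G).$$
We will see that $R_G:=\RHom(\one,A_G)$ is the symmetric algebra on the Galois invariants of $\Hom(G_{\bar K},\BG_m)\otimes\BQ$, placed in degree $0$. A connected component $\Bun_G^\alpha$ thus defines a homomorphism $R_G\to \BQ$ (its degree), and we obtain
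$$\rho_G^\alpha: A_G^\alpha:=A_G\otimes_{R_G}\BQ\to h(\Bun^\alpha_G).$$

\begin{thm} \label{t:product}
If $G_K$ is admissible, then $\rho^\alpha_G$ is an isomorphism for every $\alpha$.
\end{thm}

\sssec{}
Suppose that $G$ is reductive over a non-empty open $X'\subset X$ and has unipotent fibers elsewhere. Let $V_d$ be the Artin motive on $X'$ dual to the space of generators of degree $d$ of $\CH^*(BG_x)$. Let $M(X',V_d)$ be the motive of $X'$ with these coefficients. A bar will mean that the zeroth homology is removed.

\begin{thm} \label{t:AB}
For $G$ as above, over an arbitrary ground field, and every geometrically connected component of $\Bun_G$, we have
$$M(\Bun_G^\alpha)\simeq \Sym\Bigl(\overline M(X',V_1)\oplus\bigoplus_{d\geq 2}M(X',V_d)\{d-1\}\Bigr).$$
\end{thm}

\begin{cor} \label{c:split}
Let $G$ be a split reductive group over any field, with center of dimension $z$. Let $d_1,\dots,d_r\geq 2$ be the degrees of its root system.

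\noindent{\em(a)} For every $\alpha\in\pi_1(G)$,
$$M(\Bun^\alpha_G)\simeq M(\on{Jac}(X)\times B\BG_m)^{\otimes z}\otimes\bigotimes_{i=1}^r\,\bigoplus_{n\geq 0}M(X^{(n)})\{n(d_i-1)\}.$$

\noindent{\em(b)} If $z=0$, then with rational coefficients
$$\CH^m(\Bun^\alpha_G)\simeq\bigoplus_{n_1,\dots,n_r}\CH^{m-\sum n_i(d_i-1)}(X^{(n_1)}\times\dots\times X^{(n_r)}).$$

\noindent{\em(c)} If $z=0$ and $X$ has genus $g$, the identity
$$[\Bun_G]=|\pi_1(G)|\cdot\BL^{(g-1)\dim G}\prod_{i=1}^r\sum_{n\geq0}[X^{(n)}]\BL^{-nd_i},$$
conjectured by Behrend and Dhillon, holds in the completed Grothendieck ring of rational motives.
\end{cor}

The hypothesis of Theorem \ref{t:product} cannot be dropped in any positive characteristic:

\begin{thm} \label{t:counter}
For every prime $p$ there is a group-scheme $U$ over $\BP^1_{\BF_p}$ with unipotent fibers, such that $\Bun_U$ is a smooth geometrically connected affine fourfold and
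$$|\Bun_U(\BF_q)|=q^4+(p-1)q^2$$
for all powers $q$ of $p$. Thus over $\overline\BF_p$ we have $A_U=\one$, while $\Bun_U$ has non-trivial $\ell$-adic cohomology.
\end{thm}

\ssec{Earlier work}

\sssec{}
For constant groups, the cohomology of $\Bun_G$ was computed in \cite{AB} and \cite{Te} over $\mathbb C$, and in \cite{HS} in positive characteristic. Generically simply connected group-schemes are treated in \cite{GL}, \cite{Ga}; see also \cite{Ho}. Feng, Yun and Zhang \cite[Theorem 4.2.8]{FYZ} give the $\ell$-adic formula for reductive group-schemes, one component at a time.

On the motivic side, the closest result is that of Hoskins and Pepin Lehalleur \cite{HPL}. It is Corollary \ref{c:split}(a) for $GL_n$ and a curve with a rational point. Behrend and Dhillon \cite{BD} proved their conjecture for $SL_n$ and for $X=\BP^1$.

Commutative and pseudo-reductive groups are the ones for which Rosengarten \cite{Ro1} proved the Tamagawa number formula. In \cite{Ro2} he showed, using groups constructed by Gabber, that it fails for non-commutative wound unipotent groups. Theorem \ref{t:counter} is a geometric relative of that failure.

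\sssec{}
Our results have two limitations. The coefficients are rational, so we do not recover the integral statement of \cite{Ga}. Also, the conjecture of \cite{BD} is posed in a quotient of the completed Grothendieck ring of \emph{varieties}, and we prove only its image in motives.

\ssec{The method}

Realization functors are not known to be conservative, so we cannot start from the $\ell$-adic theorem. Instead we give a new proof of the simply connected case.

As in \cite{GL} and \cite{Ga}, the first step is non-abelian Poincar\'e duality. It becomes easy once $G$ is replaced by a deep congruence subgroup. The second step replaces Verdier duality on the Ran space. The characteristic classes of a bundle trivialized off a divisor $D$ are supported on $D$. Exponentiating them identifies the motive of the Beilinson-Drinfeld Grassmannian with a symmetric algebra built from $D$, and the colimit of these algebras over all $D$ can be read off directly.

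\ssec{Contents and conventions}

Sect. \ref{s:motives} contains the preliminaries. In Sect. \ref{s:models} we reduce Theorem \ref{t:product} to a property (AB) of $G_K$. We prove (AB) for simply connected groups in Sects. \ref{s:Poinc} and \ref{s:sc}, and for admissible groups in Sect. \ref{s:general}. Sect. \ref{s:conseq} derives Theorem \ref{t:AB} and its corollary, and Sect. \ref{s:counter} proves Theorem \ref{t:counter}.

Until Sect. \ref{s:conseq}, $k$ is algebraically closed. Prestacks are functors on affine schemes of finite type, and $\pi_Y$ is the map from $Y$ to the point. A \emph{$K$-group} is smooth, connected and affine. A \emph{model} of it is a group-scheme with that generic fiber. Weil restriction is denoted $\Res$.

\section{Motives of prestacks} \label{s:motives}

In this section we fix the sheaf theory and collect some criteria for a map to be an isomorphism.

\ssec{The sheaf theory}

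\sssec{}
Let $\DM(T)$ be the $\infty$-category of rational motivic sheaves on a scheme $T$ (\cite{CD}, \cite[Sect. 2]{RS}). We use the six operations, localization, \'etale descent, $\BA^1$-invariance, and invariance under universal homeomorphisms. The $*$-pullbacks to geometric points are jointly conservative.

On compact objects, Verdier duality $\BD$ turns $(f^*,\otimes,\one)$ into $(f^!,\otimes^!,\omega)$. We extend $\otimes^!$ by colimits, and write $\Sym^!$ for the corresponding symmetric algebra. The functor $f^!$ is symmetric monoidal for $\otimes^!$ and preserves limits and colimits. It is conservative if $f$ is surjective.

\sssec{}
Set $M(T)=\pi_{T!}\omega_T$, extend $M$ to prestacks by colimits, and set $h(\CY)=M(\CY)^\vee$. A smooth stack $\CY$ over $T$ has a relative motive $M_T(\CY)$, compatible with $*$-pullback. The object $\uHom(M_T(\CY),\omega_T)$ is a commutative algebra for $\otimes^!$, compatible with !-pullback. For $BG\to X$, this algebra is $\CB_G$.

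Given $u:M(\CY)\to N$, the diagonal of $\CY$ gives maps $u^n:M(\CY)\to\Sym^nN$. Set
$$\exp(u)=(u^n/n!)_n:M(\CY)\to\prod_n\Sym^nN.$$
For $N$ compact, this is the transpose of the algebra map $\Sym(N^\vee)\to h(\CY)$.

\sssec{} \label{sss:bounds}
Let $\DM_{\geq m}\subset\DM(k)$ be generated under colimits and extensions by the objects $M(Y)(a)[a+m]$, with $Y$ smooth and $a\in\BZ$ (the homotopy t-structure). A given compact object has no non-zero maps to $\DM_{\geq m}$ for $m\gg0$. An object is \emph{bounded below} if it lies in some $\DM_{\geq m}$.

Call $N$ \emph{coeffective} if $\RHom(M(Y)(a),N)=0$ for all smooth $Y$ and $a\geq1$. This property is stable under colimits. It holds for duals of effective motives, because motivic cohomology vanishes in negative weights.

Suppose that $N_n$ is a summand of a finite sum of objects $M(Y)\{a\}$ with $Y$ smooth and $a\geq a_n$, where $a_n\to\infty$. It follows that $\bigoplus N_n=\prod N_n$ and $\bigoplus N_n^\vee=\prod N_n^\vee$. So each of these two objects is the dual of the other.

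\ssec{Recognizing isomorphisms}

\sssec{}
Let $T$ be smooth and connected. An \emph{Artin motive} on $T$ is the object attached to a finite-dimensional $\BQ$-representation of a finite quotient of $\pi_1(T)$. Call an object \emph{cellular} if it has the form $\bigoplus_{a\geq0}V_a\{a\}$ with $V_a$ Artin.

\begin{lem} \label{l:cell}
Such a sum is also a product. A map between cellular objects is an isomorphism if its diagonal components $V_a\to V'_a$ are invertible at one geometric point.
\end{lem}

\begin{proof}
For $Y$ smooth, $H^i(Y,\BQ(a))=0$ if $i>a+\dim Y$. So a compact object has no maps to $V_a\{a\}$ for $a\gg0$, which gives the first assertion. The components $V_a\{a\}\to V'_b\{b\}$ vanish for $b<a$, and are maps of representations for $b=a$. Hence, for every $m$, the cone of our map equals the cone of its restriction to the sums over $a\geq m$. It therefore receives no maps from compact objects.
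\end{proof}

\begin{lem}[Leray-Hirsch] \label{l:LH}
Let $f:\CY\to\CZ$ be a smooth map of smooth stacks. Let $u:M(\CY)\to N$ restrict to an isomorphism on every geometric fiber of $f$. Then $(f,u):M(\CY)\to M(\CZ)\otimes N$ is an isomorphism.
\end{lem}

\begin{proof}
By descent we may assume that $\CZ$ is a scheme. The map $M_\CZ(\CY)\to\pi_\CZ^*N$ is an isomorphism at geometric points, hence an isomorphism. Apply the left adjoint of $\pi^*_\CZ$.
\end{proof}

\sssec{} \label{sss:BH}
Let $H$ be a smooth connected affine group over $k$, with Borel subgroup $\mathsf B$ and maximal torus $\sT$. Put $\ft=X_*(\sT)\otimes\BQ$. Then $\CH^*(BH)$ is the polynomial ring of Weyl invariants in $\BQ[\ft]$, see \cite{EG}. Let $c:M(BH)\to\bigoplus\one\{d_i\}$ be given by free homogeneous generators. Then $\exp(c)$ is an isomorphism.

Indeed, apply Lemma \ref{l:LH} to $B\mathsf B\to BH$ and a basis of $\BQ[\ft]$ over the invariants. It identifies $\exp(c)\otimes\on{id}_{M(H/\mathsf B)}$ with the isomorphism $M(B\sT)\simeq\Sym(\ft\{1\})$.

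In particular, $\Lambda:=h(BH)$ is the free algebra on $\bigoplus\one\{-d_i\}$.

\begin{lem} \label{l:EM} \hfill

\noindent{\em(a)} For an $H$-torsor $e:\CP\to\CY$ over a smooth stack, we have $h(\CP)\simeq h(\CY)\otimes_\Lambda\one$ and $M(\CP)\simeq\uHom_\Lambda(\one,M(\CY))$.

\noindent{\em(b)} Let $N$ be a $\Lambda$-module that is bounded below or coeffective. If $N\otimes_\Lambda\one$ or $\uHom_\Lambda(\one,N)$ vanishes, then $N=0$.
\end{lem}

\begin{proof}
The $\Lambda$-module $\one$ has a finite Koszul resolution by twists of $\Lambda$. So the two functors in (b) commute with direct images, and they differ by a twist and a shift.

We claim that $\one_\CY\otimes_\Lambda\one\to e_*\one$ is an isomorphism. For a torus this is the Gysin triangle. In general, Leray-Hirsch identifies the direct image of $\one$ along $\CP/\mathsf B\to\CY$ with $\one_\CY\otimes_\Lambda h(B\sT)$, which reduces the claim to the torus case. The same two steps show that $M_\CY(\CP)$ is dualizable, so it equals $\uHom_\Lambda(\one,\one_\CY)$. Taking direct images to the point gives (a).

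For (b), induction on the number of generators reduces us to the case where $N\simeq N\{d\}$ for some $d\geq1$. Then $N\simeq N\{md\}$ for all $m\in\BZ$. By Sect. \ref{sss:bounds}, $N$ receives no maps from compact objects.
\end{proof}

\section{Reduction to a statement about the generic fiber} \label{s:models}

We make the product formula explicit for a class of \emph{good} models, and show that its validity is independent of the model. The use of congruence subgroups for this purpose follows \cite{GL}. Throughout, $S\subset X$ is finite and $j:X'=X-S\to X$.

\ssec{The Atiyah-Bott map}

\sssec{}
Let $W=\bigoplus_{d\geq1}V_d\{d\}$ be a finite sum, with $V_d$ Artin motives on $X'$. A \emph{system of generators} for $G$ is a map
$$c:M_X(BG)\to j_!W$$
such that $\exp(c_x)$ is an isomorphism at every geometric point $x$ of $X$. We call $G$ \emph{good} if it has one. The fibers of $G$ over $S$ are then unipotent.

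Conversely, if these fibers are unipotent, the trivial bundle splits $M_X(BG)$ into $\one$ and an object extended by zero from $X'$. So it suffices to construct $c$ over $X'$. We may also arrange that $c$ is \emph{reduced}, i.e., zero on $\one$.

\begin{lem} \label{l:gen}
Suppose that the fibers of $G$ over $S$ are unipotent. Suppose that, over a finite radicial cover of $X'$, $G$ is an extension of a reductive group-scheme by a smooth one with connected unipotent fibers. Then $G$ is good.
\end{lem}

The second hypothesis holds for any $G$ once $X'$ is small enough.

\begin{proof}
The radicial cover does not change $\DM(X')$, and the unipotent kernel does not change $M_{X'}(BG)$. So let $G|_{X'}$ be reductive. By Sect. \ref{sss:BH} we may replace it by $G^{\on{ad}}\times G^{\on{ab}}$. This group is the twist of its quasi-split form by a torsor under that form. Hence
$$BG|_{X'}\simeq(\widetilde X'\times BG_0)/\Gamma,$$
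where $\widetilde X'\to X'$ is a finite \'etale Galois cover, whose group $\Gamma$ acts on the split form $G_0$ by pinned automorphisms. Take a $\Gamma$-stable space of free homogeneous generators of $\CH^*(BG_0)$.
\end{proof}

\sssec{} \label{sss:ABmap}
Let $G$ be good. The composition $\pi_X^*M(\Bun_G)\to M_X(BG)\to j_!W$ gives
$$u:M(\Bun_G)\to E:=\pi_{X*}j_!W=\bigoplus_dM(X',V_d)\{d-1\}.$$
Here $M(X',V_d)=(M(\widetilde X')\otimes V_d)_\Gamma$ for a connected $\Gamma$-cover trivializing $V_d$. An invariant rational zero-cycle of degree one on $\widetilde X'$ gives a splitting
$$E=E_0\oplus\bE,\qquad E_0=(V_1)_\Gamma\otimes\one.$$
Let $\bar u$ be the $\bE$-component of $u$.

The reduced motive of a smooth curve is the sum of at most one copy of $\one\{1\}$ and an object whose high symmetric powers vanish (\cite{AEH}). Hence Sect. \ref{sss:bounds} applies to the objects $\Sym^n\bE$. Moreover, $\RHom(\Sym^n\bE,\one)=0$ for $n>0$, since $\RHom(M(Y),\one)=\BQ^{\pi_0(Y)}$ for smooth $Y$.

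The map $\Sym^!(\BD j_!W)\to\CB_G$ induced by $c$ is an isomorphism over $X'$ and on the !-fibers at $S$, hence an isomorphism. Therefore
$$A_G=\Sym(E^\vee),\qquad R_G=\Sym(E_0^\vee),\qquad A_G^\alpha=\Sym(\bE^\vee).$$
The transpose of $\rho^\alpha_G$ is the \emph{Atiyah-Bott map}
$$\Phi_G^\alpha=\exp(\bar u):M(\Bun_G^\alpha)\to(A_G^\alpha)^\vee=\Sym(\bE).$$
As a map to $(A^\alpha_G)^\vee$, it does not depend on $c$, and it is functorial in the stack $BG\to X$.

We say that $G$ \emph{satisfies} (AB) if all the maps $\Phi^\alpha_G$ are isomorphisms. By Sect. \ref{sss:bounds}, all the $\rho^\alpha_G$ are then isomorphisms too.

\ssec{Congruence subgroups}

\sssec{}
Let $O$ be the semi-local ring of $X$ at $S\neq\emptyset$, and let $\varpi$ generate its radical. Let $Y$ be a flat affine $O$-scheme of finite type, with a section $e$ whose ideal is $I$. Assume that $Y$ is smooth along $e$ and that $Y_K$ is smooth. For $m\geq1$ set
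$$Y(m)=\Spec O[Y][\varpi^{-m}I].$$
This iterated dilatation (\cite[Sect. 3.2]{BLR}) is smooth. Its closed fibers are vector spaces with linear coordinates $\varpi^{-m}t$, $t\in I/I^2$.

For a group-scheme $G$, gluing with $G|_{X'}$ gives a group-scheme $G(m)$. A $G(m)$-bundle is a $G$-bundle trivialized along $mS$.

\begin{lem} \label{l:congr} \hfill

\noindent{\em(a)} A pointed map $Y_K\to Y'_K$ extends to $Y(m)\to Y'$ for $m\gg0$. If its differential at $e$ is integral, then for $m\gg0$ it extends to a map $Y(m)\to Y'(m)$, given on closed fibers by the reduction of the differential.

\noindent{\em(b)} For $S$ large enough, any short exact sequence of $K$-groups extends to a short exact sequence of good group-schemes.
\end{lem}

\begin{proof}
(a) A function $f\in K[Y]$ vanishing at $e$ lies in some $\varpi^{-a}I$. For $m>a$ it is regular on $Y(m)$ and zero on the closed fibers. If $df_e$ is integral, then $f\in t+\varpi^{-a}I^2$ for some $t\in I$ and some $a$. For $m>a$, the function $\varpi^{-m}f$ is then regular and equals $\varpi^{-m}t$ on the closed fibers. Apply this to the pullbacks of finitely many generators of $O[Y']$.

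(b) Let $\mathfrak m\subset K[G_K]$ be the ideal of the unit. Lift a basis of a given lattice in $\mathfrak m/\mathfrak m^2$ to elements $t_i$, and complete them by elements $s_l\in\mathfrak m^2$ to generators of the algebra. Each $s_l$ is a polynomial of order $\geq2$ in these generators. So for $a\gg0$ the scheme $Y=\Spec O[\varpi^{-a}t_i,\varpi^{-a}s_l]$ has $I/I^2$ free on the $\varpi^{-a}t_i$, and is smooth along $e$. By (a), the group structure extends to $Y(m)$ for $m\gg0$.

For a smooth surjection $G_K\to Q_K$, choose the lattices so that the map of Lie lattices is onto, and use the same $a$ and $m$ for both groups. By (a), we get a homomorphism that is linear and surjective on closed fibers. Its kernel is smooth with connected fibers. Now spread out over a small $X'$, glue, and apply Lemma \ref{l:gen}.
\end{proof}

\ssec{Changing the model}

\sssec{}
For a commutative algebra $\CB$ on $X$, write $\CB_S=\bigotimes_{x\in S}i_x^!\CB$. If $\CB\to\CB'$ is an isomorphism over $X'$, then
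\begin{equation} \label{e:glue}
\int_X\CB'\simeq\Bigl(\int_X\CB\Bigr)\otimes_{\CB_S}\CB'_S.
\end{equation}
Indeed, let $L_x$ be the left adjoint of $i_x^!$ on algebras. We have $i_x^!L_x=\on{id}$, and $L_x(-)$ is the unit algebra away from $x$; both assertions can be checked on free algebras. So $\CB'$ is the pushout of $\CB$ along $\bigotimes L_xi_x^!\CB\to\bigotimes L_xi_x^!\CB'$. Finally, $\int_X$ preserves pushouts, and $\int_XL_x=\on{id}$.

\sssec{}
Let $G^\flat$ be the first congruence subgroup of $G$ at a point $x$. Then $\Bun_{G^\flat}\to\Bun_G$ is a $G_x$-torsor, so the two stacks have the same components.

\begin{prop} \label{p:flat} \hfill

\noindent{\em(a)} $A_G$ is coeffective, and $R_G=R_{G^\flat}$.

\noindent{\em(b)} $\rho_G^\alpha$ is an isomorphism if and only if $\rho^\alpha_{G^\flat}$ is.

\noindent{\em(c)} If $G$ is good, so is $G^\flat$, and {\em(AB)} for $G$ is equivalent to {\em(AB)} for $G^\flat$.
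\end{prop}

\begin{proof}
Choose generators over a small $X'$, and apply \eqref{e:glue} to $\Sym^!(j_!\BD W)\to\CB_G$. This presents $A_G$ as a relative tensor product of three free algebras. Their generators are dual to compact effective motives, since $\pi_{X'*}W$ and the $i_y^*j_*W$ are effective. So $A_G$ is coeffective.

Put $\Lambda=h(BG_x)$. By \eqref{e:glue}, $A_{G^\flat}=A_G\otimes_\Lambda\one$. The cone of $A_G\to A_{G^\flat}$ is thus a finite extension of shifts of objects $A_G(-d)$ with $d\geq1$, and it is killed by $\RHom(\one,-)$. This proves (a). Finitely many such steps make any $G$ good, so we also obtain the description of $R_G$ in Sect. \ref{sss:statement}.

By Lemma \ref{l:EM}(a), we have $\rho^\alpha_{G^\flat}=\rho_G^\alpha\otimes_\Lambda\one$. If $G$ is good, its generators over $X'-x$ serve for $G^\flat$, and $\Phi^\alpha_{G^\flat}=\uHom_\Lambda(\one,\Phi^\alpha_G)$. The cone of $\rho^\alpha_G$ is coeffective, and the cone of $\Phi_G^\alpha$ is bounded below. Apply Lemma \ref{l:EM}(b).
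\end{proof}

\begin{cor} \label{c:model}
If one good model of a $K$-group satisfies {\em(AB)}, then all good models do, and the maps $\rho^\alpha$ are isomorphisms for all models.
\end{cor}

\begin{proof}
Let $G,G'$ be two models. Take $S$ so large that they agree over $X'$ and Lemma \ref{l:gen} applies there. Lemma \ref{l:congr}(a) gives maps
$$G'(m_3)\to G(m_2)\to G'(m_1)\to G(1).$$
The composition of two consecutive arrows induces on $\Bun$ a torsor under a connected unipotent group. So it induces isomorphisms on $\pi_0(\Bun)$, $M(\Bun)$ and $M_X(B-)$. Hence each arrow does. Apply Proposition \ref{p:flat}.
\end{proof}

From now on we regard (AB), and the connectedness of $\Bun_G$, as properties of $G_K$.

\section{Non-abelian Poincar\'e duality} \label{s:Poinc}

In this section and the next, $G_K$ is semi-simple and simply connected. We prove a motivic version of the non-abelian Poincar\'e duality of \cite{GL}, for one convenient model.

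\ssec{The statement}

\sssec{}
By Steinberg's theorem (see \cite[8.6]{BS}), torsors over $K$ under connected reductive groups are trivial. So $G_K$ is quasi-split. A maximal torus in a Borel subgroup is induced, so the big cell is an open subset of an affine space.

We choose $S\neq\emptyset$ and a good model $G$, semi-simple over $X'$, with the following property:

\medskip

\noindent$(*)$ Some open neighborhood of $G|_S$ in $G$ is isomorphic over $X$ to an open neighborhood of $\BA^N\times S$ in $\BA^N\times X$.

\medskip

To obtain it, start with any model. Embed an open set $\{f\neq0\}\subset G_K$, where $f(e)=1$, into $\BA^N_K$ by functions $f_i/f^b$. After an affine change of coordinates, $f_i(e)=0$ and the $df_i$ form a basis of $I/I^2$. Pass to $G(m)$ with $m\gg0$. By the proof of Lemma \ref{l:congr}(a), $f$ equals $1$ on the closed fibers, and the $\varpi^{-m}f_i$ are coordinates on them. The map $(\varpi^{-m}f_i/f^b)$ is then a fiberwise open embedding of smooth $O$-schemes, hence an open embedding. This gives $(*)$.

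\sssec{}
For an affine scheme $T$, consider the relative effective Cartier divisors $D\subset T\times X$ disjoint from $T\times S$. They form a filtered poset. Their complements are cofinal among the open neighborhoods of $T\times S$. Indeed, given a closed set disjoint from $T\times S$, a high power of an ample line bundle has a section that vanishes on it and is invertible along $T\times S$. Since $S\neq\emptyset$, this section is non-zero on every fiber.

Let $\Gr_D(T)$ be the set of $G$-bundles on $T\times X$ with a trivialization off $D$. Pulling $D$ back to $T$-schemes defines the Beilinson-Drinfeld Grassmannian $\Gr_{T,D}$, which is ind-proper over $T$. Define a prestack by $\Gr(T)=\on{colim}_D\Gr_D(T)$.

\begin{thm} \label{t:Poinc}
The map $M(\Gr)\to M(\Bun_G)$ is an isomorphism.
\end{thm}

\ssec{Proof of Theorem \ref{t:Poinc}}

\sssec{}
Let $\mathcal U\subset\Bun_G$ be the full sub-prestack of bundles that are trivial near $T\times S$. The fiber of $\Gr$ over a $T$-point of $\mathcal U$ is $T\times G^{\on{germ}}$. Here $G^{\on{germ}}(T)$ is the set of Zariski germs of sections of $G$ along $T\times S$.

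By $(*)$, this prestack is isomorphic to that of germs of maps to $\BA^N$, which is $\BA^1$-contractible by scaling. Hence $M(\Gr)\simeq M(\mathcal U)$.

By descent, it remains to show that every $k$-point $\CP$ of $\Bun_G$ lies in the image of a smooth map from a scheme that factors through $\mathcal U$.

\sssec{}
The torsor $\CP_K$ is trivial, so it is a smooth rational variety and has weak approximation. For $y\in S$, the set $\CP(\widehat\CO_y)$ is non-empty and open in $\CP(K_y)$. So $\CP$ has a section over a neighborhood of $S$. Fix a point $x\notin S$ of that neighborhood.

We now use the tangent space argument of \cite{He}. Since $X-x$ is affine, the map $\mathfrak g(K_x)\to H^1(X,\on{ad}\CP)$ is surjective. The group $G$ is split over $K_x$. Being simply connected, it has a Lie algebra spanned by the conjugates of root vectors: the coroots span the Lie algebra of the torus, so this reduces to $SL_2$.

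Choose homomorphisms $u_1,\dots,u_n:\BG_a\to G_{K_x}$ whose derivatives span $H^1(X,\on{ad}\CP)$ over $k$. Regluing $\CP$ at $x$ by $u_1(a_1)\cdots u_n(a_n)$ gives a map $\BA^n_k\to\mathcal U$. Its composition to $\Bun_G$ sends $0$ to $\CP$ and is smooth at $0$. \qed

\section{The simply connected case} \label{s:sc}

We keep the model of Sect. \ref{s:Poinc}, with the reduced system of generators coming from Lemma \ref{l:gen}. Here $V_1=0$, so $E=\bE$. We will first prove a local form of the Atiyah-Bott formula, and then take a colimit.

\ssec{The local statement}

\sssec{}
Let $\mathbf C$ be the category of pairs $(T,D)$ as above. A morphism $(T,D)\to(T',D')$ is a map $f:T\to T'$ with $D\leq f^*D'$. Consider the projections $g:\Gr_{T,D}\to T$, $q:D\to T$ and $r:D\to X'$. Set
$$\CA_{T,D}=g_!\omega,\qquad\CE_{T,D}=q_*r^!W.$$
Both objects are covariant in $D$. By properness, both commute with !-pullback in $T$. The inclusion $D\subset T\times X$ gives a map $\CE_{T,D}\to\pi_T^!E$ that forgets the support.

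\sssec{}
For $y:Y\to X$, let $\mathbf F(Y)$ be the pointed space $\Maps(\omega_Y,y^!j_!W\{1\})$. We can view $c$ as a pointed map $BG\to\mathbf F$ of \'etale sheaves over $X$. On both sides, take the fiber of restriction from $T\times X$ to $T\times X-D$. By localization, we obtain a map
$$\Gr_D(T)\to\Maps(\omega_T,\CE_{T,D}),$$
natural in $T$ and $D$. Apply it to all $T$-schemes, and exponentiate with respect to $\otimes^!$. This gives maps
$$\phi_{T,D}:\CA_{T,D}\to\prod_n\Sym^{!,n}(\CE_{T,D}),$$
natural on $\mathbf C$. After forgetting supports, they give the restriction of $\exp(u)$ to $\Gr_{T,D}$.

\begin{prop} \label{p:local}
The above product is also a direct sum, and $\phi_{T,D}$ is an isomorphism.
\end{prop}

\begin{proof}
Both assertions can be checked after !-pullback along a surjection, and both depend only on the support of $D$. So we may assume that $T$ is smooth and connected, and that $D$ is a disjoint union of $m$ graphs. We may also assume that the formal neighborhood of each graph carries a coordinate and a splitting of $G$.

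Then $\Gr_{T,D}\simeq T\times\Gr_0^m$, where $\Gr_0$ is the affine Grassmannian of the split form $G_0$. The Schubert cells show that $M(\Gr_0)$ is cellular. The object $\CE_{T,D}$ is the sum of the !-pullbacks of $W$ to the $m$ graphs. So, up to the factor $\omega_T$, its $n$-th symmetric power involves only twists $\{a\}$ with $a\geq n$.

Lemma \ref{l:cell} now gives the first assertion, and reduces the second to $T=\on{pt}$. By excision, $\phi$ is then the tensor product of the maps attached to the individual points of $D$, so we may take $m=1$. \'Etale locally, $G$ and $c$ are constant. By \'etale excision we may therefore replace $(X,D,G)$ by $(\BP^1,0,G_0)$.

Let $c_i$ be the generators of $\CH^*(BG_0)$, let $\CP$ be the universal bundle on $\Gr_0\times\BP^1$, and put $\tau_i=\int_{\BP^1}c_i(\CP)$. Up to factorials, the diagonal components of $\phi$ are the matrices of integrals of monomials in the $\tau_i$ over Schubert varieties. The $c_i$ are polynomials in Chern classes of representations defined over $\BZ$. The integrals can be computed on Demazure resolutions, which are smooth and proper over $\BZ$. So they are independent of $k$, and we may take $k=\mathbb C$.

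In that case $\CP$ defines a homotopy equivalence $\Gr_0(\mathbb C)\to\Omega^2BG_0(\mathbb C)$, see \cite[Sect. 8.6]{PS}. The $c_i$ identify $BG_0(\mathbb C)$ rationally with $\prod K(\BQ,2d_i)$. Hence the $\tau_i$ freely generate $H^*(\Gr_0(\mathbb C),\BQ)$, and the matrices are invertible.
\end{proof}

\ssec{Local implies global}

\begin{thm} \label{t:sc}
If $G_K$ is semi-simple and simply connected, then $\Bun_G$ is connected and {\em(AB)} holds.
\end{thm}

\begin{proof}
Let $D^n$ be the $n$-th fiber power of $D$ over $T$. We claim that, as prestacks,
$$\underset{\mathbf C}{\on{colim}}\,\Gr_{T,D}\simeq\Gr,\qquad\underset{\mathbf C}{\on{colim}}\,D^n\simeq X'^{\,n}.$$
The value of either colimit on $Y$ is the homotopy type of the category of pairs $(T,D)$ equipped with a $Y$-point of the corresponding term. Consider the full subcategory where $Y\to T$ is the identity. Its inclusion has a right adjoint, given by pullback. So the value is the filtered colimit over divisors on $Y\times X$. This is $\Gr(Y)$ in the first case. In the second it is $X'(Y)^n$, since any $n$ graphs lie in some $D$.

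Now apply $\on{colim}_{\mathbf C}\pi_{T!}$ to Proposition \ref{p:local}. The source becomes $M(\Gr)$, which is $M(\Bun_G)$ by Theorem \ref{t:Poinc}. For the target, base change gives
$$\pi_{T!}(\CE_{T,D}^{\otimes^!n})\simeq\pi_{D^n!}\,r_n^!(W^{\boxtimes n}),\qquad r_n:D^n\to X'^{\,n}.$$
The functor $(y:Y\to X'^{\,n})\mapsto\pi_{Y!}y^!(W^{\boxtimes n})$ extends to a colimit-preserving functor on prestacks over $X'^{\,n}$. By the claim, forgetting supports thus gives an isomorphism
$$\underset{\mathbf C}{\on{colim}}\,\pi_{T!}(\CE_{T,D}^{\otimes^!n})\simeq E^{\otimes n}.$$
Take coinvariants of the symmetric group and sum over $n$. We find that $\exp(u):M(\Bun_G)\to\Sym(E)$ is an isomorphism. Connectedness follows from $\Hom(\Sym(E),\one)=\BQ$.
\end{proof}

\section{Admissible groups} \label{s:general}

In this section we prove (AB) for all admissible groups. By Corollary \ref{c:model}, this gives Theorem \ref{t:product}. The way we use structure theory is modeled on \cite{Co} and \cite{Ro1}.

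\ssec{Weil restrictions and retracts}

\sssec{} \label{sss:Weil}
Property (AB) is clearly stable under products. It is also stable under Weil restriction along a finite map of curves $f:Y\to X$, separable or not.

Indeed, choose $S$ so that over $X'$ the map $f$ is a composition of a radicial map and an \'etale one. Let $G'$ be good on $Y$ relative to $f^{-1}(S)$, and set $G=\Res_{Y/X}G'$. The composition $f^*M_X(BG)\to M_Y(BG')\to j_!W'$ gives a map $M_X(BG)\to j_!f_*W'$. It is a system of generators, because $G_x\to\prod_{f(y)=x}G'_y$ is surjective with smooth connected unipotent kernel. We have $\Bun_G=\Bun_{G'}$, and the two maps $u$ coincide.

\sssec{} \label{sss:retract}
Let $G_1\to G_2\to G_3$ be homomorphisms of $K$-groups. By Lemma \ref{l:congr}, they extend to good models with a common $S$. Suppose that the composition induces an isomorphism on $M_X(B-)$ and an isomorphism $M(\Bun^\alpha_{G_1})\to M(\Bun^\beta_{G_3})$. Then $\Phi^\beta_{G_3}$ is a retract of an Atiyah-Bott map for $G_2$. So it is an isomorphism if $G_2$ satisfies (AB).

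\ssec{Commutative groups}

\sssec{}
We use the main theorem of \cite{AEH}. Let $J$ be a smooth connected commutative algebraic group over $k$. Let $a:M(J)\to M_1(J)$ be the summation map to the motive of the sheaf $J\otimes\BQ$. Then $\Sym^iM_1(J)=0$ for $i\gg0$, and $\exp(a)$ is an isomorphism. In particular, multiplication by $n\neq0$ acts on the $i$-th summand by $n^i$, hence invertibly on $M(J)$.

\begin{prop} \label{p:comm}
Every commutative $K$-group $C$ satisfies {\em(AB)}.
\end{prop}

\begin{proof}
Translation by a $C$-bundle is an automorphism of $BC\to X$, so it suffices to treat the neutral component. For $\BG_a$, take the model $\CO(-x)$; then $\Bun$ is an affine space.

For $\BG_m$, take the first congruence subgroup at a point $x$, with $c$ the first Chern class. The neutral component is $J=\on{Jac}(X)$, and $\bE$ is the reduced motive of $X-x$. Since $c$ is additive, $\bar u$ factors through $a$. The Abel-Jacobi map gives $\bE\to M(J)$, whose composition with $a$ is an isomorphism (\cite[Sect. 3.4]{Vo}). Its composition with $\bar u$ is given by the class of the diagonal, so it is the identity. Thus $\exp(\bar u)$ identifies with $\exp(a)$.

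In characteristic $0$, $C$ is the product of a torus and a vector group. In characteristic $p$, the quotient of $C$ by its maximal torus is killed by a power of $p$. Up to isogeny, any torus is a direct factor of an induced one. So we may assume that multiplication by some $n\neq0$ factors as $C\to P\to C$, with $P$ an induced torus. By Sect. \ref{sss:Weil}, $P$ satisfies (AB).

The automorphism groups $\Gamma(X,C(m))$ form a descending chain of group-schemes of finite type over $k$, with trivial intersection. So they are trivial for $m\gg0$. The neutral component of $\Bun_{C(m)}$ is then a smooth connected commutative algebraic group, and $n$ acts invertibly on its motive. It also acts invertibly on $M_X(BC(m))$, as one sees on fibers. Apply Sect. \ref{sss:retract}.
\end{proof}

\ssec{Extensions}

\begin{prop} \label{p:ext}
Let $1\to H\to G\to Q\to1$ be an exact sequence of good group-schemes with a common $S$. Assume that every geometric point of $\Bun_Q$ lifts to a $G$-bundle $\CP$ such that the twist $H^\CP$ satisfies {\em(AB)}. Assume also one of the following:

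\noindent{\em(i)} the stacks $\Bun_{H^\CP}$ are connected;

\noindent{\em(ii)} $H_K$ is central, and is a product of groups $\Res_{L/K}\BG_m$.

Then $G$ satisfies {\em(AB)} if and only if $Q$ does.
\end{prop}

\begin{proof}
\emph{Generators.} Choose maximal tori $\sT_H\subset\sT_G$ in the fibers at a point $x\in X'$. By conjugacy of maximal tori and connectedness, $G_x=H_x\cdot Z_{G_x}(\sT_H)$. So the Weyl group of $G_x$ acts on $\ft_H$ through that of $H_x$. Averaging shows that $\CH^*(BG_x)\to\CH^*(BH_x)$ is surjective.

Split the resulting surjection of local systems of indecomposables. This gives a component $c':M_X(BG)\to j_!W'$ of the generators of $G$ whose restriction to $BH$ is a system of generators, by Lemma \ref{l:cell}. The condition is fiberwise, so the same holds for each $BH^\CP$. By Lemma \ref{l:LH} for $BG_x\to BQ_x$, the pair $(c_Q,c')$ is a system of generators for $G$.

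\emph{Components.} The map $f:\Bun_G\to\Bun_Q$ is smooth, since its obstructions lie in $H^2$ of a coherent sheaf on a curve. It is surjective, with geometric fibers $\Bun_{H^\CP}$. We claim that it maps each component $\Bun_G^\alpha$ onto a component $\Bun_Q^\beta$, with connected geometric fibers. In case (i) this is clear.

In case (ii), $\Bun_H$ acts transitively on the fibers. So the images of the components are open sets that are equal or disjoint, and each is a component. The components of $\Bun_H$ are distinguished by their degrees. Hence the $E'_0$-component of $u'$, which is a locally constant function on $\Bun_G$, separates the components of any fiber. This proves the claim.

\emph{Conclusion.} The map $\Phi^\alpha_G$ factors as
$$M(\Bun_G^\alpha)\xrightarrow{(f,\,\exp\bar u')}M(\Bun^\beta_Q)\otimes\Sym(\bE')\xrightarrow{\Phi_Q^\beta\otimes\on{id}}\Sym(\bE_Q)\otimes\Sym(\bE').$$
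The first arrow is an isomorphism by Lemma \ref{l:LH}. Since $\one$ is a summand of $\Sym(\bE')$, the second is an isomorphism if and only if $\Phi^\beta_Q$ is.
\end{proof}

\begin{cor} \label{c:ext}
Let $H_K\subset G_K$ be a normal subgroup that is either split unipotent or as in {\em(ii)}. Then $G_K$ satisfies {\em(AB)} if and only if $G_K/H_K$ does.
\end{cor}

\begin{proof}
The derived series of a split unipotent group consists of split groups, so we may assume that $H_K$ is commutative. Choose models by Lemma \ref{l:congr}(b).

Take a $Q$-bundle over an algebraically closed field $\kappa$. The corresponding twist of $H$ over $\kappa(X)$ is of the same kind, since splitness is insensitive to separable extension (\cite[Theorem B.3.4]{CGP}). Its $H^2$ over $\kappa(X)$ vanishes (by Tsen's theorem in case (ii)), and so does its $H^1$ over each completion. Hence the bundle lifts generically, and the lift glues with lifts over the remaining formal discs.

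Case (ii) now follows from Propositions \ref{p:comm} and \ref{p:ext}. In the unipotent case we need that $M(\Bun_H)=\one$ for every commutative split unipotent group. We have seen this for $\BG_a$. It follows in general by induction on the dimension, from Proposition \ref{p:ext}(i) with kernel $\BG_a$.
\end{proof}

\ssec{Pseudo-reductive groups}

\sssec{}
Since $k$ is perfect, we have $[K:K^p]=p$ in characteristic $p$. We use the following facts from \cite[Sects. 7.1--7.3, 9.9, 10.1--10.2]{CGP}; see also \cite[Sect. 2.3]{Co}.

\medskip

\noindent(P1) A pseudo-reductive $K$-group is a product of Weil restrictions of \emph{basic non-reduced} groups (these occur only for $p=2$) and of a central quotient
\begin{equation} \label{e:standard}
(\Res_{K'/K}G'\rtimes C)/\Res_{K'/K}C'.
\end{equation}
Here $K'$ is a finite reduced $K$-algebra. The fibers of $G'$ are semi-simple simply connected or \emph{basic exotic} (the latter only for $p=2,3$), and this condition is insensitive to separable extension. The group $C$ is commutative and acts through automorphisms of $G'$ over $K'$. Finally, $C'$ is a Cartan subgroup of $G'$, which may be prescribed.

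\medskip

\noindent(P2) A basic exotic or basic non-reduced group $H$ has a homomorphism $f:H\to\bar H$ that is bijective on $F$-points for every separable extension $F/K$ with $[F:F^p]=p$. In the non-reduced case, $\bar H=\Res_{K^{1/2}/K}Sp_{2n}$. In the exotic case, $\bar H$ is simply connected of type $B$, $C$, $F_4$ or $G_2$. If this group is split, then $H$ has a Cartan subgroup that is a product of copies of $\BG_m$ and $\Res_{K^{1/p}/K}\BG_m$.

\medskip

For a reductive group, \eqref{e:standard} is just $(G^{\on{sc}}\rtimes\sT)/\sT^{\on{sc}}$, and the next lemma is not needed.

\begin{lem} \label{l:exotic}
A group $H$ as in {\em(P2)} satisfies {\em(AB)}, and $\Bun_H$ is connected.
\end{lem}

\begin{proof}
Let $H_{[n]}$ be the Weil restriction of $H$ along the $n$-th power of the absolute Frobenius of the base. Thus $H_{[n]}(T)=H(T^{(p^n)})$, and the relative Frobenius of $T$ defines a surjective homomorphism $\nu:H_{[n]}\to H$.

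The limit of the groups $\bar H_{[n]}$ is Kato's relative perfection of $\bar H$ (\cite{Ka}). It is integral, and its relative Frobenius over $K$ is an isomorphism. So its function field $F$ is as in (P2). Lifting the tautological $F$-point of $\bar H$ to $H$, we get a rational map $s:\bar H_{[n]}\dashrightarrow H$ with $f\circ s=\nu$, for some $n$. On the dense set of separable points, $s$ agrees with the group isomorphism $f^{-1}\circ\nu$. Hence $s$ extends to a homomorphism, and the composition
$$H_{[n]}\to\bar H_{[n]}\xrightarrow{s}H$$
equals $\nu$.

Take a good model of $H$. Then $\nu:\Bun_{H_{[n]}}\to\Bun_H$ is an iterated relative Frobenius over $k$, so it is an isomorphism on motives and on $\pi_0$. On a geometric fiber over $X$, $\nu$ is a quotient by a smooth connected unipotent group followed by a Frobenius. So it is an isomorphism on $M_X(B-)$.

The group $\bar H_{[n]}$ is a Weil restriction of a semi-simple simply connected group. Both assertions now follow from Theorem \ref{t:sc} and Sects. \ref{sss:Weil} and \ref{sss:retract}.
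\end{proof}

\sssec{End of the proof of Theorem \ref{t:product}}
By Corollary \ref{c:ext} and Proposition \ref{p:comm}, we may assume that $G_K$ is pseudo-reductive. By (P1), Lemma \ref{l:exotic} and Sect. \ref{sss:Weil}, we may assume that it has the form \eqref{e:standard}.

By Steinberg's theorem, the semi-simple fibers of $G'$ are quasi-split, and for the exotic fibers $\bar H$ is split. So we can choose $C'$ such that $\Res_{K'/K}C'$ is as in Proposition \ref{p:ext}(ii). By Corollary \ref{c:ext}, it remains to treat $H\rtimes C$, where $H=\Res_{K'/K}G'$.

Choose good models of the sequence $H\to H\rtimes C\to C$. Its splitting extends to $C(m)$ for $m\gg0$. Every $C$-bundle over an algebraically closed field comes from a $C(m)$-bundle, so it lifts to a bundle $\CP$. Generically, $H^\CP$ is the Weil restriction of a twist of $G'$. By Theorem \ref{t:sc} and Lemma \ref{l:exotic}, it satisfies (AB), and $\Bun_{H^\CP}$ is connected. Propositions \ref{p:ext}(i) and \ref{p:comm} finish the proof. \qed

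\section{The explicit formulas} \label{s:conseq}

\ssec{Proof of Theorem \ref{t:AB}}

Let $X$ and $G$ be defined over a field $k_0$. Passing to the perfect closure does not change $\DM(k_0)$, so assume that $k_0$ is perfect.

The constructions of Lemma \ref{l:gen} and Sect. \ref{sss:ABmap} give $c$, $u$ and $E=E_0\oplus\bE$ over $k_0$, where $E_0$ is now an Artin motive. The bound on the twists in $\Sym^n\bE$ holds over a finite extension, hence over $k_0$ by transfer. So we have a map
$$\exp(\bar u):M(\Bun^\alpha_G)\to\bigoplus_n\Sym^n\bE.$$
Its pullback to the algebraic closure is an isomorphism by Sect. \ref{s:general}, and this pullback is conservative. \qed

\medskip

Taking the $\ell$-adic realization and dualizing gives the Atiyah-Bott formula for $\ell$-adic cochains, compatibly with products and with the Galois action.

\ssec{Proof of Corollary \ref{c:split}}

Here $X'=X$ and the $V_d$ are constant. We have $\Sym^nM(X)=M(X^{(n)})$ and $\Sym(\overline M(X))=M(\on{Jac}(X)\times B\BG_m)$. This gives (a), and applying $\Hom(-,\one\{m\})$ gives (b).

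In (c), we complete $K_0$ of compact motives along the subgroups generated by the duals of compact objects of $\DM^{\on{eff}}(n)$. The class $[\Bun_G]$ is the image of the class defined in \cite{BD} under $Y\mapsto[M^c(Y)]$.

Fix $n$. By the Harder-Narasimhan stratification, $\Bun^\alpha_G$ has a quasi-compact open substack whose complement has codimension $\geq n$ (\cite[Sect. 3]{BD}). This open substack is a global quotient. So some vector bundle over it contains an open algebraic space $Y$, again with complement of codimension $\geq n$.

By the Gysin triangles, the cone of $M(Y)\to M(\Bun_G^\alpha)$ lies in $\DM^{\on{eff}}(n)$. The same is then true of the map from $M(Y)$ to the finite sum of the terms of twist $<n$ in (a). Poincar\'e duality on $Y$ shows that
$$[\Bun_G^\alpha]=\lim_{n\to\infty}\BL^{(g-1)\dim G}[M(Y)^\vee].$$
The dual of $M(X^{(m)})\{m(d-1)\}$ is $M(X^{(m)})\{-md\}$. Summing over $\alpha$ gives (c). \qed

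\section{A counterexample in characteristic $p$} \label{s:counter}

We now prove Theorem \ref{t:counter}. The group $U$ is a Heisenberg group in the spirit of Gabber's example (see \cite{Ro2}). We build it from the Cartier operator, as in the duality theory of \cite{AM}.

\ssec{The group}

\sssec{}
Let $X=\BP^1$ over $\BF_p$, with Frobenius $\phi:X\to X$. We regard vector bundles as additive group-schemes. For a line bundle $\mathcal N$, the norm is a homomorphism $\nu:\phi_*\mathcal N\to\mathcal N$. It is multiplicative in $\mathcal N$, and $\phi^*\nu(v)=v^p$. The Cartier operator is a map of vector bundles $\sC:\phi_*\Omega\to\Omega$. In local coordinates $t$ and $s=t^p$, with $0\leq i<p$,
$$\nu\Bigl(\sum a_it^i\Bigr)=\sum a_i^ps^i,\qquad\sC\Bigl(\sum a_it^i\,dt\Bigr)=a_{p-1}\,ds.$$

Let $L=\CO(-2)$, and let $\eta$ be a section of $\Omega\otimes L^{-p-1}\simeq\CO(2p)$ with simple zeros. Using $L^{-p}=\phi^*L^{-1}$, define
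$$\theta:\phi_*L\to\Omega\otimes L^{-1}\simeq\CO,\qquad\theta(v)=\sC(\eta v)-\nu(\eta v^p).$$
Set $Z=\ker(\sC-\nu:\phi_*\Omega\to\Omega)$ and $H=\ker(\theta)$.

\sssec{}
Center the coordinates at a geometric point, and write $\eta=\sum e_it^i\,dt$. On the fibers, the two maps are
$$a_{p-1}-a_0^p\qquad\text{and}\qquad\sum_ie_{p-1-i}\,a_i-e_0^p\,a_0^{p^2}.$$
The first can be solved for $a_{p-1}$, and so can the second if $e_0\neq0$. If $e_0=0$, then $e_1\neq0$, and the second is a non-zero linear form. So both maps are smooth and surjective, and $Z$ and $H$ are smooth with connected unipotent fibers.

\sssec{}
Consider the bi-additive map
$$b:\phi_*L\times\phi_*L\to\phi_*\Omega,\qquad b(v,w)=\eta(vw^p+v^pw).$$
Linearity of $\sC$ and multiplicativity of $\nu$ give
\begin{equation} \label{e:b}
(\sC-\nu)\,b(v,w)=\theta(v)\nu(w)+\nu(v)\theta(w).
\end{equation}
So $b$ maps $H\times H$ to $Z$. We let $U=Z\times H\times H$, with the group law
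$$(z,v,w)(z',v',w')=(z+z'+b(v,w'),\,v+v',\,w+w').$$

\ssec{Counting bundles}

\sssec{}
We have $H^0(X,\Omega)=0$, and $\sC-\nu$ acts on the line $H^1(X,\Omega)$ by $z\mapsto z-z^p$. Hence $\Bun_Z=\BZ/p$. For affine $T$, the group $H^2(T\times X,Z)$ is the cokernel of $z\mapsto z-z^p$ on $\CO(T)$, which vanishes \'etale locally.

Similarly, $H$ has no non-zero global sections, and there is an exact sequence
$$0\to H^0(X,\CO)\xrightarrow{\delta}\Bun_H\to H^1(X,L)\to0.$$
Both outer terms are $\BG_a$, so $\Bun_H\simeq\BA^2$. Therefore $\Bun_U\to\Bun_H\times\Bun_H$ is a $\BZ/p$-torsor over $\BA^4$. An $\BF_q$-point $(\xi,\xi')$ lifts if and only if the cup product
$$\xi\cup\xi'\in H^2(X_{\BF_q},Z)\simeq\BF_p$$
vanishes, where the identification is by the trace. In that case it has $p$ lifts.

\sssec{}
By \eqref{e:b}, pairing with $H$ maps the exact sequence that defines $H$ to the one that defines $Z$. Let $\bar\xi\in\BF_q$ be the image of $\xi$ in $H^1(X_{\BF_q},L)$. Compatibility of cup products with boundary maps gives
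$$\delta(a)\cup\xi=\pm\on{Tr}(a\bar\xi^p),\qquad\xi\cup\delta(a)=\pm\on{Tr}(a\bar\xi^p).$$
If $\xi$ is in the right kernel, the first formula gives $\bar\xi=0$. Then $\xi=\delta(a)$, and the second formula gives $a=0$. So the cup product is a non-degenerate $\BF_p$-valued pairing on a group of order $q^2$, and
$$|\Bun_U(\BF_q)|=p\Bigl(q^2+(q^2-1)\frac{q^2}{p}\Bigr)=q^4+(p-1)q^2.$$
By the Lang-Weil estimate, $\Bun_U$ is geometrically connected. If it had the $\ell$-adic cohomology of a point, the trace formula would give exactly $q^4$ points.

On the other hand, the fibers of $U$ are unipotent, so $\CB_U=\omega_X$ and $A_U=\one$. \qed

\begin{thebibliography}{CGP}

\bibitem[AB]{AB} M.~Atiyah and R.~Bott, \emph{The Yang-Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem[AEH]{AEH} G.~Ancona, S.~Enright-Ward and A.~Huber, \emph{On the motive of a commutative algebraic group}, Doc. Math. 20 (2015).

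\bibitem[AM]{AM} M.~Artin and J.~Milne, \emph{Duality in the flat cohomology of curves}, Invent. Math. 35 (1976).

\bibitem[BD]{BD} K.~Behrend and A.~Dhillon, \emph{On the motivic class of the stack of bundles}, Adv. Math. 212 (2007).

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BS]{BS} A.~Borel and T.~Springer, \emph{Rationality properties of linear algebraic groups II}, T\^ohoku Math. J. 20 (1968).

\bibitem[CD]{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge, 2015.

\bibitem[Co]{Co} B.~Conrad, \emph{Finiteness theorems for algebraic groups over function fields}, Compos. Math. 148 (2012).

\bibitem[EG]{EG} D.~Edidin and W.~Graham, \emph{Characteristic classes in the Chow ring}, J. Algebraic Geom. 6 (1997).

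\bibitem[FYZ]{FYZ} T.~Feng, Z.~Yun and W.~Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, arXiv:2601.18557.

\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{The Atiyah-Bott formula for the cohomology of the moduli space of bundles on a curve}, arXiv:1505.02331.

\bibitem[GL]{GL} D.~Gaitsgory and J.~Lurie, \emph{Weil's conjecture for function fields}, preprint, 2014; Volume I, Ann. of Math. Stud. 199, 2019.

\bibitem[He]{He} J.~Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann. 347 (2010).

\bibitem[Ho]{Ho} Q.~Ho, \emph{The Atiyah-Bott formula and connectivity in chiral Koszul duality}, arXiv:1610.00212.

\bibitem[HPL]{HPL} V.~Hoskins and S.~Pepin Lehalleur, \emph{A formula for the Voevodsky motive of the moduli stack of vector bundles on a curve}, arXiv:1809.02150.

\bibitem[HS]{HS} J.~Heinloth and A.~Schmitt, \emph{The cohomology rings of moduli stacks of principal bundles over curves}, Doc. Math. 15 (2010).

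\bibitem[Ka]{Ka} K.~Kato, \emph{Duality theories for the $p$-primary \'etale cohomology I}, in: Algebraic and topological theories, Kinokuniya, 1986.

\bibitem[PS]{PS} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford, 1986.

\bibitem[Ro1]{Ro1} Z.~Rosengarten, \emph{Tamagawa numbers and other invariants of pseudo-reductive groups over global function fields}, arXiv:1806.10723.

\bibitem[Ro2]{Ro2} Z.~Rosengarten, \emph{Pathological behavior of arithmetic invariants of unipotent groups}, arXiv:1907.06225.

\bibitem[RS]{RS} T.~Richarz and J.~Scholbach, \emph{The intersection motive of the moduli stack of shtukas}, Forum Math. Sigma 8 (2020).

\bibitem[Te]{Te} C.~Teleman, \emph{Borel-Weil-Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. 134 (1998).

\bibitem[Vo]{Vo} V.~Voevodsky, \emph{Triangulated categories of motives over a field}, in: Ann. of Math. Stud. 143, 2000.

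\end{thebibliography}

\end{document}
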